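# Buffon's needle near a self-similar Cantor set: the exact asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G$ be a planar Cantor set generated by $L$ homotheties of ratio $1/L$ with disjoint pieces, and let $\mathcal G_n$ be the $n$-th stage of its construction. Bond and Volberg proved that $\operatorname{Fav}(\mathcal G_n)\le Ce^{-c\sqrt{\log n}}$. We find the asymptotics of $\operatorname{Fav}(\mathcal G_n)$ for every such set. If some projection of $\mathcal G$ is a finite union of intervals, then $\operatorname{Fav}(\mathcal G_n)\sim\kappa\log n/n$. Otherwise $\operatorname{Fav}(\mathcal G_n)\sim\kappa'/n$. Both constants are explicit. For the Sierpinski gasket, $\kappa=9/\pi$.

## 1. Introduction

The **Favard length** of a compact set $E\subset\mathbb R^2$ is
$$\operatorname{Fav}(E)=\frac1\pi\int_0^\pi|\operatorname{proj}_\theta E|\,d\theta .$$
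Up to normalization, it is the chance that a randomly dropped line meets $E$.

Let $S_i(z)=z_i+z/L$, $1\le i\le L$, with non-collinear centres $z_i$. Let $\mathcal G$ be the attractor and $\mu$ its natural probability measure. We assume that the **pieces** $S_i\mathcal G$ are disjoint, as in the usual construction from $L$ disjoint discs. Fix a closed disc, or another convex body, containing $\mathcal G$. Let $\mathcal G_n$ be the union of its images under all $n$-fold compositions of the $S_i$.

Besicovitch's theorem gives $\operatorname{Fav}(\mathcal G_n)\to0$, and Mattila [Mat] proved $\operatorname{Fav}(\mathcal G_n)\gtrsim1/n$. The first upper bounds are in [PS] and [T]. Nazarov, Peres and Volberg [NPV] proved a power law for the four-corner set. Power or almost-power laws for other special classes followed in [LZ], [BV], [BLV], [LM] and [Mar]. Recently Marshall and Uriarte-Tuero [MU] reached $(\log n)^A/n$ for the four-corner set, whose lower bound $\log n/n$ is due to Bateman and Volberg [BaV]. Examples with rotations and exponent close to $1$ are in [JMMR]. For general $\mathcal G$, the best earlier bound we know is $e^{-c\sqrt{\log n}}$, from [BV].

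For *random* Cantor sets, Chang, Shmerkin and Suomala [CSS] found a dichotomy between the rates $1/n$ and $\log n/n$. We prove such a dichotomy for every deterministic $\mathcal G$.

Call $\theta$ an **interval direction** if $\operatorname{proj}_\theta\mathcal G$ is a finite union of intervals. In such a direction, only finitely many unordered pairs $\{z,z'\}$ from different pieces have the same projection. Let $V(\theta)$ be the sum of $|z-z'|$ over these pairs.

Next, take the measure $|z-z'|^{-1}d\mu(z)\,d\mu(z')$ on ordered pairs from different pieces. Push it forward to the angle $\theta$ for which $\operatorname{proj}_\theta z=\operatorname{proj}_\theta z'$. We shall see that the image has a density $\varrho(\theta)$.

**Theorem 1.** *(i) If $\mathcal G$ has an interval direction, then*
$$\operatorname{Fav}(\mathcal G_n)\sim\kappa\,\frac{\log n}{n},\qquad \kappa=\frac4\pi\sum_\theta\frac{|\operatorname{proj}_\theta\mathcal G|^2}{V(\theta)}\in(0,\infty),$$
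*where the sum is over the interval directions in $[0,\pi)$.*

*(ii) Otherwise $1/\varrho$ is integrable, and*
$$\operatorname{Fav}(\mathcal G_n)\sim\frac{2}{\pi n}\int_0^\pi\frac{d\theta}{\varrho(\theta)} .$$

**Theorem 2.** *Every set with $L=3$ is of type (i). For the Sierpinski gasket of [BV], whose convex hull has side $\sqrt3/2$,*
$$\operatorname{Fav}(\mathcal S_n)\sim\frac9\pi\,\frac{\log n}{n}.$$
*For $L\ge4$, almost every admissible choice of centres is of type (ii).*

The guiding picture is that the number of discs on a needle behaves like a critical branching process of variance $\varrho(\theta)$. Kolmogorov's law then predicts a projection of length $2/(n\varrho(\theta))$. We justify this prediction, and then study the small values of $\varrho$.

Several tools are borrowed. Stopping at high stacks and propagating by self-similarity comes from [NPV]; see also [MU]. Halving the depth is the induction on scales of [BCT]. Lemma 7 is a quantitative almost-everywhere form of a consequence of Shmerkin's theorem [Sh]. The monotonicity in (2.1) is in [Bon]. The link with tilings goes back to [K], [LW] and [O]. Section 6 uses Sidon's Riesz product argument and a compactness argument close to [Sm].

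## 2. Definitions and plan of the proof. The Sierpinski gasket

### 2.1. Definitions

Assume $0\in\mathcal G$ and $\operatorname{diam}\mathcal G\le1$. Write $z=(a,b)$, $\pi_tz=a+tb$ and $\mu_t=\pi_t\mu$. The slope $t$ ranges over an arbitrary bounded interval. Constants may depend on that interval and on $\mathcal G$. We omit integer parts.

For a word $w$, put $z_w=S_w(0)$. The set $S_w\mathcal G$ is a **cylinder** of generation $|w|$. A superscript $w$ means that $\mu$ is restricted to this cylinder. Define
$$Tg(x)=\sum_i g\big(L(x-\pi_tz_i)\big),\qquad g\star g(h)=\int g(x)g(x+h)\,dx .$$

Fix a large $A_0$. Let $U_n=\bigcup_{|w|=n}(\pi_tz_w+L^{-n}[-A_0,A_0])$. Write $u_n$ for its indicator, $p_n$ for its length and $\#U_n$ for its number of components. The set $U_n$ contains the $L^{-n}$-neighbourhood of $U_{n+1}$, and $u_{n+1}=\min(1,Tu_n)$. Hence
$$d_n:=p_n-p_{n+1}=\int(Tu_n-1)_+\ \text{ is nonincreasing},\qquad \#U_n\lesssim L^nd_n\lesssim\#U_{n+1}.\tag{2.1}$$
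The components of $\pi_t\mathcal G_n$ have length $\gtrsim L^{-n}$, so
$$p_{n+m}\le(1+CL^{-m})\,|\pi_t\mathcal G_n|,\qquad |\pi_t\mathcal G_n|\le p_n.\tag{2.2}$$

For a kernel $\chi$, put $\chi_k(x)=L^k\chi(L^kx)$. With $\psi(x)=(1-|x|)_+$ and $\omega(x)=e^{-|x|}$, set
$$f_k=\mu_t*\psi_k,\qquad F_k=\mu_t*\omega_k,\qquad E_k=\|f_k\|_2^2 .$$
Then $p_kE_k\ge1$, and self-similarity gives
$$\rho_k:=E_k-E_{k-1}=\sum_{i\ne i'}\langle f_k^i,f_k^{i'}\rangle .$$
Corollary 9 will show that $\rho=\lim\rho_k$ exists almost everywhere, and that
$$M=1+\sum_{k\ge1}|\rho_k-\rho|$$
belongs to $L^{1+c}(dt)$. Note that $E_k\lesssim M+k\rho$.

Let $\mathcal T$ be the set of slopes of interval directions. For $t_0\in\mathcal T$, let $p(t_0)=|\pi_{t_0}\mathcal G|$. Let $v(t_0)$ be the sum of $|b-b'|$ over the pairs that define $V$. Lemma 13 will show that all components of $\pi_{t_0}\mathcal G$ have a common length $h(t_0)$, and that $\sum_{\mathcal T}p/v<\infty$.

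### 2.2. The three main estimates

Let $N$ be large and $J=C_1\log N$, where $C_1$ is a large constant.

**Proposition 3.** *Outside a set of $t$ of measure $O(N^{-10})$, if $\rho\ge1/N$ then*
$$p_n\lesssim\frac1n\Big(\frac{E_J}{\rho}+J\Big)\lesssim\frac1n\Big(\frac M\rho+J\Big),\qquad 1\le n\le N .$$

**Proposition 4.** *For each $\eta\in(0,1/2)$ there are $\delta,c>0$ such that the set $\Omega_N=\{\rho\ge N^{\eta-1},\ \|f_J\|_\infty\le N^\delta\}$ satisfies*
$$\int_{\Omega_N}\Big|p_N-\frac2{N\rho}\Big|\,dt\lesssim N^{-c}\int\frac{dt}{1+N\rho}.$$

**Proposition 5.** *There are $\gamma,c>0$, and for small $\epsilon$ a set $B_\epsilon$ with $\int_{B_\epsilon}M\lesssim\epsilon^{1+c}$, such that the following holds outside $B_\epsilon$. The set $\{\rho\le\epsilon\}$ is the union of the intervals*
$$I(t_0,\epsilon)=\{t:|t-t_0|\le\epsilon\,p(t_0)^2/v(t_0)\},\qquad t_0\in\mathcal T,\quad h(t_0)\ge\epsilon^\gamma,$$
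*and $M\lesssim1/p(t_0)$ on $I(t_0,\epsilon)$.*

*Proof of Theorem 1.* Cover the directions by two charts $|t|\le1$, with axes chosen so that $\pm1\notin\mathcal T$. By (2.2), it suffices to evaluate $\int_{-1}^1p_N\mathsf w\,dt$ in each chart, where $\mathsf w=(1+t^2)^{-3/2}$. Proposition 5 gives
$$\int_{\{\rho\le\epsilon\}}M\lesssim\epsilon,\qquad\int_{\{\rho\le\epsilon\}}\mathsf w=(\kappa_1+o(1))\epsilon,\qquad\kappa_1=2\sum_{t_0\in\mathcal T,\ |t_0|<1}\frac{\mathsf w\,p^2}{v}.\tag{2.3}$$
With Lemma 7 below, this yields $|\Omega_N^c|\lesssim N^{-c}$. Propositions 3 and 4 now give
$$\int p_N\mathsf w=\frac2N\int_{\Omega_N}\frac{\mathsf w}{\rho}+O\Big(\int_{\Omega_N^c}\min\Big(1,\frac M{N\rho}\Big)\Big)+o\Big(\frac1N\Big).\tag{2.4}$$

If $\mathcal T$ is empty, Proposition 5 shows that $M/\rho\in L^1$. Dominated convergence then gives $N\int p_N\mathsf w\to2\int\mathsf w/\rho$.

In general, by (2.3), the points with $\rho\notin[N^{\eta-1},N^{-\eta}]$ contribute $O(\eta\log N/N)$ to (2.4). For fixed $t_0\in\mathcal T$, the norm $\|f_J\|_\infty$ stays bounded on $|t-t_0|\le N^{-\eta/2}$, by (3.1) below. Since $\sum p/v$ converges, the integral of $M$ over $\{\rho\le\epsilon,\ \|f_J\|_\infty>N^\delta\}$ is $o(\epsilon)$, uniformly for $N^{\eta-1}\le\epsilon\le N^{-\eta}$. Summing dyadically in $\epsilon$ and using (2.3), we get
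$$\int p_N\mathsf w=\big(2\kappa_1+O(\eta)+o(1)\big)\frac{\log N}{N}.$$
Let $\eta\to0$. Finally, $\mathsf w p^2/v=|\operatorname{proj}_\theta\mathcal G|^2/V(\theta)$, and $\mathsf w\,dt/\rho=d\theta/\varrho$ by Corollary 9. ∎

*Proof of Theorem 2.* For $L=3$, Lemma 13 shows that the interval directions are the three in which the centres project to an arithmetic progression. For a gasket of side $s$, these are the directions of the sides. There the projection has length $s$ and $V=2s/\sqrt3$. Hence $\kappa=6\sqrt3\,s/\pi$.

In any interval direction, the vector of projected centres is an affine image of a nonconstant integer vector, again by Lemma 13. For $L\ge4$ this confines the centres to a countable union of null sets. ∎

## 3. The Fourier-analytic part

### 3.1. The setup

A star on $f_k^w$ or $\rho_k$ means that $k$ is replaced by $k-C$. This constant may be increased a bounded number of times.

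Let $\chi$ be Lipschitz with compact support. Then $\mu_t*\chi_{j+m}=T^j(\mu_t*\chi_m)$. The following quantities are $\lesssim f_k^{w*}(x)$, even after $(t,x)$ is moved by $O(L^{-k})$:

- $|\mu_t^w*\chi_k|$, and $L^{-k}$ times the size of its gradient in $(t,x)$;
- the number of generation-$k$ subcylinders of $S_w\mathcal G$ that project within $O(L^{-k})$ of $x$.

We have $\|f_k\|_q\le\|f_{k+1}\|_q\le L\|f_k\|_q$. So starring, or moving $t$ by $O(L^{-k})$, changes these norms by bounded factors. For $|w|\le j$,
$$f^w_{j+m}\lesssim\|f_m\|_\infty f_j^{w*},\qquad\|f_{j+m}\|_\infty\lesssim\|f_j\|_\infty\|f_m\|_\infty .\tag{3.1}$$

Separation of the pieces gives **transversality**: if $z,z'$ lie in different pieces and $|\pi_t(z-z')|$ is small, then $|b-b'|\gtrsim1$.

Let $\sigma$ be the image of $|b-b'|^{-1}\sum_{i\ne i'}\mu^i\times\mu^{i'}$ under the map to the root $t$ of $\pi_t(z-z')=0$. For large $k$ and large fixed $C$,
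$$\rho_k(t)\lesssim L^k\sigma\big(t+L^{-k}[-C,C]\big)\lesssim\rho_k^*(t).\tag{3.2}$$

For $g$ supported in a fixed bounded interval, put
$$\lambda_j(g)=L^{-j}\sum_{|w|=|w'|=j,\ w_1\ne w_1'}g\big(L^j\pi_t(z_w-z_{w'})\big).$$
Thus $\rho_{j+m}=\lambda_j(f_m\star f_m)$.

**Lemma 6.** *Let $g\ge0$ be independent of $t$, let $j$ be large and $|I|\approx L^{-j}$. For a fixed dilate $I^+$ of $I$,*
$$\int_I\lambda_j(g)\,dt\lesssim\|g\|_1\,\sigma(I^+),\qquad\int_I\lambda_j(g)^2\,dt\lesssim L^j\|g\|_2^2\,\sigma(I^+)^2 .$$

*Proof.* At most $CL^{2j}\sigma(I^+)$ pairs contribute. For each of them, the argument of $g$ is affine in $t$ with slope of size $\approx L^j$. Apply the triangle inequality. ∎

**Lemma 7.** *For every $\epsilon>0$ there is $c>0$ with $|\{t:\|f_k\|_\infty>L^{\epsilon k}\}|\lesssim L^{-ck}$.*

*Proof.* Since $\|f_k\|_\infty^q\lesssim L^k\int f_k^q$, it suffices to prove the same statement for $\int f_k^q$, for every integer $q$. We use induction on $q$, the case $q=1$ being trivial. We have
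$$\int f_k^{q+1}\le\int f_{k-1}^{q+1}+CZ_k,\qquad Z_k=\sum_{i\ne i'}\int(f_k^i)^qf_k^{i'}.$$

Let $m=\lceil k/2\rceil$. Let $I$ be an $L$-adic interval of generation $m$, and $t_0\in I$. Cut $I\times\mathbb R$ into squares of side $L^{-m}$. On one square, $f_k^i$ is dominated by a sum of $P\lesssim f_m^{i*}$ functions $g(L^m(x-\pi_tz_w))$, where $g$ is $f_m^*$ at $t_0$. Likewise $f_k^{i'}$ is dominated by $P'\lesssim f_m^{i'*}$ such functions. By Hölder's inequality and transversality, the square contributes $\lesssim P^qP'L^{-2m}\|g\|_q^q$. Hence
$$\int_IZ_k\lesssim\|g\|_q^q\int_IZ_m^*,$$
where $Z_m^*$ is formed from the starred functions.

Iterate $s$ times, on the set of $t$ where $\int f_m^q\le L^{\epsilon m}$ at the $s$ depths involved. The integral of $Z_k$ over that set is $\lesssim L^{\epsilon k+qk/2^s}$. Take $s$ large, apply Markov's inequality, and sum over depths between $\epsilon k$ and $k$. The smaller depths are bounded trivially. ∎

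### 3.2. Convergence of the energy increments

Let $y=(i-i')/L$, where $i,i'$ are independent and uniform in $\{0,\dots,L-1\}$. Then $f_k(x)=\mathbb Ef_{k+1}(x+L^{-k}y)$. Put
$$D_k(x)=f_{k+1}(x+L^{-k}y)-f_k(x),\qquad\Gamma_k=\mathbb ED_k^2,\qquad R_m=D_m\star D_m .$$
For each $y$ we have $D_k=\mu_t*\chi_k$, where $\chi$ is Lipschitz, compactly supported and of mean zero. Also $D_k^2\lesssim\Gamma_k$ and $\int\Gamma_k=\rho_{k+1}$. Estimates below are uniform in $y$.

Call a sequence of sets $B_m$ **negligible** if $|B_m|+\sigma(B_m)\lesssim L^{-cm}$ for some $c>0$.

**Lemma 8.** *For some $c>0$, $\|R_m\|_2\le L^{-cm}$ outside a negligible sequence of sets.*

*Proof.* Let $\tau$ be the Fourier decay exponent of Lemma 17. Write $H(\alpha)$ for the statement that $\{E_m>L^{\alpha m}\}$ is negligible. It is trivial for $\alpha>1$.

Assume $H(\alpha)$, fix $\eta>0$, and put $\alpha_1=(\alpha-2\tau)_+$. For $t_0$ outside a negligible set we have $E_m\le L^{\alpha m}$ and
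$$\int_{|\xi|\approx L^l}|\hat\mu_{t_0}|^4\lesssim L^{(\alpha-2\tau)l}\quad\text{for all }l\ge\eta m.\tag{3.3}$$
Hence $\|f_m^*\star f_m^*\|_2^2\lesssim L^{(\alpha_1+\eta)m}$ at $t_0$.

Let $I$ be the $L$-adic interval of generation $m$ containing $t_0$, and let $k\in\{2m,2m+1\}$. Near $I$, the function $\rho_k^*$ is dominated by $\lambda_m(f_m^*\star f_m^*)$, with the profile frozen at $t_0$. Also $L^m\sigma(I^+)\lesssim E_m(t_0)$. So (3.2) and Lemma 6 give
$$\int_I\rho_k\,d\sigma\lesssim\int_{I^+}(\rho_k^*)^2dt\lesssim L^{(\alpha+\alpha_1+\eta)m}\sigma(I^{+}).$$
Also $\int\rho_k\,dt\lesssim1$. Markov's inequality and summation in $k$ give $H(\alpha')$ for every $\alpha'>(\alpha+\alpha_1)/2$.

After finitely many steps we reach $\alpha<2\tau$. The lemma then follows from (3.3), Plancherel's theorem and $|\hat\chi(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$. ∎

We have $\|\partial_tR_m\|_\infty\lesssim L^{2m}$. Freeze $R_m$ on intervals of length $L^{-j}$ and use Lemma 6. For $j\ge3m$ and $|I|\ge L^{-j}$ we obtain
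$$\int_I\lambda_j(|R_m|)\,dt\lesssim\int_{I^+}\big(\|R_m\|_1+L^{-m}\big)d\sigma\lesssim L^{-cm},\tag{3.4}$$
where $I^+$ is the $CL^{-j}$-neighbourhood of $I$. The last step uses Lemma 8 and $\|R_m\|_1\le\|D_m\|_1^2\lesssim1$.

**Corollary 9.** *For some $c>0$, $\|\rho_k-\rho\|_{L^{1+c}(dt)}\lesssim L^{-ck}$. Moreover $d\sigma=\rho\,dt$ and $M\in L^{1+c}$.*

*Proof.* We have
$$\rho_{k+1}-\rho_k=\sum_{i\ne i'}\mathbb E\langle D_k^i,D_k^{i'}\rangle=\mathbb E\lambda_{k-m}(R_m).\tag{3.5}$$
Apply (3.4) with $m=k/4$, and interpolate with $\|\rho_k\|_\infty\lesssim L^k$. Finally, $\rho_k\,dt\to\sigma$ weakly. ∎

### 3.3. Local orthogonality

Put $\|g\|_{(s)}=\sup\{|\int gW|:|W|\le1,\ |W'|\le1/s\}$. Then $\|Tg\|_{(s)}\le\|g\|_{(Ls)}$. The next lemma says that the local variance is $\rho f_k$, as it would be for a branching process.

**Lemma 10.** *For $k\ge j$, $\ \int\|\Gamma_k-\rho f_k\|_{(L^{j-k})}\,dt\lesssim kL^{-cj}$.*

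*Proof.* Let $m=j/8$ and $Q_l=\Gamma_l-T\Gamma_{l-1}=\sum_{i\ne i'}\mathbb ED_l^iD_l^{i'}$. Then
$$\Gamma_k-\rho f_k=T^{k-4m}(\Gamma_{4m}-\rho f_{4m})+\sum_{4m<l\le k}T^{k-l}Q_l .$$
Since $\Gamma_{4m}$ and $f_{4m}$ have bounded support, the first term has norm $\lesssim|\rho_{4m+1}-\rho|+L^{4m-j}(\rho_{4m+1}+\rho)$.

Expand $Q_l$ over pairs of words of length $l-m$. Each product lives on an interval of length $CL^{m-l}$. Therefore
$$\|Q_l\|_{(L^{j-l})}\lesssim\mathbb E\lambda_{l-m}(|R_m|)+L^{m-j}\rho_l^* .$$
Integrate, using (3.4) and Corollary 9. ∎

## 4. The probabilistic part

### 4.1. The proof of Proposition 3

Let $x_0$ be distributed according to Lebesgue measure. Put $x_{k+1}=x_k+L^{-k}y_k$, with independent copies $y_k$ of $y$. On this $\sigma$-finite space, $X_k=f_k(x_k)$ is a martingale of mass $1$ with conditional variance $\Gamma_k(x_k)$. Also $|x_l-x_k|\le L^{-k}$ for $l\ge k$.

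Fix $2J\le n\le N$ and $K>1$. Call an $L$-adic interval $Q$ of generation at most $n$ **heavy** if $\mu_t(CQ)>K|Q|$, where $C$ is large and fixed. Any bounded dilates of the heavy intervals cover a set of measure $\lesssim1/K$, by the Vitali lemma.

Let $\zeta$ be the first $k$ such that $x_k$ lies in a heavy interval of generation $k$. Then $\{\zeta\le n\}$ has measure $\lesssim1/K$, and $X_k\le K$ before time $\zeta$. At time $k=\zeta$, only $O(K)$ cylinders of generation $k$ can affect the future. By Minkowski's inequality, the conditional second moment of $X_{\zeta+J}$ is $\lesssim K^2E_J$. Thus
$$\sum_{J\le k<n}\int W_k\Gamma_k\le\mathbb EX^2_{(\zeta+J)\wedge n}\lesssim KE_J,\qquad W_k(x)=\mathbb P(\zeta>k-J\mid x_k=x).$$

The function $\mathbb P(\zeta>j\mid x_j=x)$ is constant on intervals of generation $j$. So $W_k$ is within $CL^{-J}$ of a function with Lipschitz constant $CL^{k-J}$. Also
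$$\int W_kf_k\ge q:=\mathbb E[X_n;\ \zeta>n].$$
Lemma 10 now gives $n\rho q\lesssim KE_J+N^{-2}$, outside a set of $t$ of measure $O(N^{-10})$.

Take $K=cn\rho/E_J$, so that $q\le1/4$. Consider one of the $L^n$ intervals forming $U_n$. If its distance from each heavy $Q$ exceeds $2|Q|$, then it contributes $L^{-n}$ to $q$. The remaining intervals cover measure $\lesssim1/K$. Hence $p_{2n}\le C/K+qp_n$, that is,
$$2np_{2n}\le CE_J/\rho+\tfrac12np_n .$$
This inequality is trivial when our choice gives $K\le1$. Iterate it, starting from $np_n\lesssim J$ for $n\le4J$. ∎

### 4.2. A fourth moment estimate

Let $\bar\rho$ be the average of $\rho$ on $L$-adic intervals of generation $J$. Since $|\partial_t\rho_k|\lesssim L^{2k}$, Corollary 9 gives $\|\rho-\bar\rho\|_1\lesssim L^{-cJ}$. So we may replace $\rho$ by $\bar\rho$, both in Proposition 4 and in Lemma 10.

Fix a dyadic $r\ge N^{\eta-1}/4$. Let $\Omega$ be the union of the intervals of generation $J$ that meet $\Omega_N$ and satisfy $r\le\bar\rho<2r$. Put
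$$K=Nr,\qquad\Lambda=CN^\delta,\qquad[g]=\frac1{|\Omega|}\int_\Omega\int g\,dx\,dt .$$
We may assume $|\Omega|\ge N^{-2}$. For $C_1$ large, errors of size $N^CL^{-cJ}$ are then harmless, and we omit them.

On and near $\Omega$ we have $\|f_k\|_\infty\le(C\Lambda)^{\lceil k/J\rceil}$, and $r\lesssim\Lambda$. For $k\ge J$, the mean of $\rho_k^*$ on $\Omega$ is $\lesssim r$. The exponents of $\Lambda$ below do not depend on $\delta$.

Let $\sum'$ run over triples of distinct words of length $J$ that do not all have the same first letter.

**Lemma 11.** *For $k\ge2J$, $\ \big[\sum'f_k^{A_1}f_k^{A_2}f_k^{A_3}\big]\lesssim\Lambda^Cr$.*

*Proof.* For $k\le C_2J$, the $x$-integral is $\lesssim\|f_k\|_\infty\rho_k$, which suffices. For $k\ge C_2J$ we bound the increment from $k$ to $k+1$.

Put $m=k/10$ and $j=k-m$, and expand over words of length $j$. The increment is a sum of integrals of products
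$$\prod_{\nu=1}^3g_\nu\big(L^j(x-\pi_tz_{w_\nu})\big).$$
One $g_\nu$, say $g_1$, is $D_m$ with $y=0$. The others are $f_m$ or $f_{m+1}$. Each product is supported on a $t$-interval of length $O(L^{-j})$. Each such interval carries $\lesssim L^j\|f_j\|_\infty^2$ triples.

Freeze $t$ in the $g_\nu$, at a cost of $O(L^{-m})$ in the integrand. The second coordinates $b_\nu$ of the $z_{w_\nu}$ differ pairwise by $\gtrsim L^{-J}$. Put $v_1=b_2-b_3$, and so on cyclically. By Fourier inversion, the integral over the whole $(t,x)$-plane has size at most
$$L^{-2j}\int\prod_\nu|\hat g_\nu(v_\nu\xi)|\,d\xi\lesssim L^{J-2j}\|\hat g_1\|_4\|\hat g_2\|_{8/3}\|\hat g_3\|_{8/3}\lesssim L^{J-2j}\|R_m\|_2^{1/2}\|f_m\|_\infty^2 .$$
Triples whose $t$-interval contains an endpoint of $\Omega$ contribute $\lesssim L^{J-j}\|f_j\|_\infty^2\|f_m\|_\infty^3$ in total.

All the supremum norms here are at most $L^{\epsilon k}$, where $\epsilon=O(1/C_1)$. By Lemma 8, the increment of the integral over $\Omega$ is therefore $\lesssim L^{J-ck}$. Choose $C_2$ large and sum over $k\ge C_2J$. ∎

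Now let $W_k=\min\{1,(2-N^{-4}F_{k-J})_+\}$. Its Lipschitz constant in $(t,x)$ is $\lesssim L^{k-J}$, and $|\{x:W_k<1\}|\lesssim N^{-4}$. Near its support, $f_k^*\lesssim\Lambda N^4$.

**Lemma 12.** *For $4J\le k\le N$, $\ [W_kD_k^4]\lesssim\Lambda^CrK$.*

*Proof.* For $k=4J$, use $[D_k^4]\lesssim\Lambda^Cr$. Since $F_{k-J}\ge F_{k-J}^i$, self-similarity gives
$$[W_kD_k^4]\le[W_{k-1}D_{k-1}^4]+\Big[W_k\Big(D_k^4-\sum_i(D_k^i)^4\Big)\Big].$$
It suffices to bound the last term above by $C\Lambda^Cr^2$.

Expand $D_k=\sum_{|A|=J}D_k^A$. At any point only $O(\Lambda)$ summands are nonzero. Also $|D_k^A|\lesssim f_k^{A*}\lesssim\Lambda f_{k-J}^{A*}$, by (3.1). Rescaling Lemma 10 allows us to replace $\Gamma_k^A$ by $\bar\rho f_k^A$ against weights of size $N^C$ that are Lipschitz at scale $L^{J/2-k}$.

*Terms with at least three distinct words.* Their sum is bounded by
$$C\Lambda^3\sum{}'\,\Gamma_k^{A_1}f_{k-J}^{A_2*}f_{k-J}^{A_3*}.$$
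Replace $\Gamma_k^{A_1}$ by $\bar\rho f_k^{A_1}\lesssim r\Lambda f_{k-J}^{A_1*}$. Lemma 11 gives the bound $\Lambda^Cr^2$.

*Terms with two words $A,B$.* These words have different first letters. Bounding $(D_k^B)^2$ by $C\Gamma_k^B$, we must treat $(D_k^A)^3D_k^B$ and $(D_k^A)^2\Gamma_k^B$.

Let $b_A,b_B$ be the second coordinates of $z_A,z_B$. Average over the translations
$$(t,x)\mapsto(t+s,\ x+sb_A),$$
where $s$ has density $\psi_{k-J/2}$. Up to errors $N^CL^{-J/2}$, these translations preserve $\Omega$, $W_k$ and $D_k^A$, and they shift the $B$-factor in $x$ by $s(b_A-b_B)$. By transversality, we may therefore smooth the $B$-factor at scale $\approx L^{J/2-k}$.

This smoothing makes $D_k^B$ negligible, since its kernel has mean zero. It turns $\Gamma_k^B$ into a function that is $\lesssim r\Lambda f_{k-J}^{B*}$, up to a negligible error. Replacing $(D_k^A)^2$ as in the first case, we obtain the bound
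$$Cr^2\Lambda^2\Big[\sum_{i\ne i'}f_{k-J}^{i*}f_{k-J}^{i'*}\Big]\lesssim r^3\Lambda^2\lesssim\Lambda^3r^2 .\qquad∎$$

### 4.3. The proof of Proposition 4

Fix $n\in[N/2,N]$ and define
$$\beta_k=\Big(K^{9/10}+\tfrac12\bar\rho\,(n-k)\Big)^{-1},\qquad G_k=\int(1-e^{-\beta_kf_k})\,dx .$$
Let $5J\le k<n$, $\beta=\beta_{k+1}$ and $W=\prod_{l=k-J}^kW_l$. Note that $\beta_{k+1}-\beta_k=\frac12\bar\rho\beta_k\beta_{k+1}$. Taylor's formula gives
$$G_{k+1}-G_k=-\frac{\beta^2}2\int We^{-\beta f_k}(\Gamma_k-\bar\rho f_k)+O\Big(\beta^3\,\mathbb E\!\int W|D_k|^3+\beta^3r^2+JN^{-4}\Big).$$
By Lemma 12 and Cauchy–Schwarz, $[W|D_l|^3]\lesssim\Lambda^CrK^{1/2}$ for $k-J\le l\le k$.

Replace $e^{-\beta f_k}$ by $e^{-\beta f_{k-J}}$. The difference $f_k-f_{k-J}$ is a sum of $J$ functions $D_l$ with $y=0$. By Hölder's inequality and $[f_k^2]\lesssim\Lambda+K$, the cost is
$$\beta^3\big[W|f_k-f_{k-J}|(\Gamma_k+\bar\rho f_k)\big]\lesssim\beta^3J\Lambda^CrK^{1/2}.$$
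After this replacement, the main term is negligible by Lemma 10.

Summing in $k$, the mean of $|G_n-G_{5J}|$ on $\Omega$ is $\lesssim J\Lambda^CK^{-6/5}$. Also $G_{5J}=\beta_{5J}+O(\beta_{5J}^2\Lambda^C)$. Since $K\gtrsim N^\eta$, for small $\delta$ we obtain
$$\frac1{|\Omega|}\int_\Omega\Big|G_n-\frac2{n\bar\rho}\Big|\,dt\lesssim\frac{N^{-c}}K.\tag{4.1}$$

The inequality $p_N\ge G_N$, taken with $n=N$, gives the lower bound.

For the upper bound, divide the line into intervals $Q$ of length $L^{-n}/8$. For a large constant $l$, self-similarity gives $|U_{n+l+m}\cap Q|\le p_m\mu_t(3Q)$. Hence, by concavity,
$$p_{n+l+m}\le\int\min(1,Cp_mf_n)\le\frac{G_n}{1-\exp(-\beta_n/(Cp_m))}.$$
Take $m=NK^{-1/20}$ and $n=N-l-m$. Proposition 3 gives $\beta_n/p_m\gtrsim K^{1/20}/(\Lambda J)\ge N^c$. Now use (4.1) and sum over $r$. ∎

## 5. The set of small values of $\rho$

### 5.1. Interval directions

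**Lemma 13.** *Let $t_0\in\mathcal T$ and $U=\pi_{t_0}\mathcal G$.*

1. *The measure $\mu_{t_0}$ is normalized Lebesgue measure on $U$. After a translation, $U$ is a union of cells of a grid $h\mathbb Z$, and every component of $U$ has length $h$.*
2. *The set $\mathcal D=\{L\pi_{t_0}z_i/h\}$ consists of integers and contains $0,1$. It is a direct sum of progressions $G\{0,\dots,g-1\}$, where each $G$ divides a power of $L$.*
3. *We have $p/v\lesssim h$. The number of $t_0$ with $h\ge L^{-k}$ is $O(k^C)$. Consequently $\sum_{\mathcal T}p/v<\infty$.*

*Proof.* Comparing lengths shows that the projected pieces are essentially disjoint. So normalized Lebesgue measure on $U$ is invariant, and equals $\mu_{t_0}$.

Translate so that the first component of $U$ is $[0,h]$. The sets $L^jU$ exhaust $[0,\infty)$. Hence $U$ tiles $[0,\infty)$ by the translations in the set $\mathcal L$ of finite sums $\sum_{j\ge1}L^j\pi_{t_0}z_{w_j}$. The least positive element of $\mathcal L$ is $h$, so no component of $U$ is longer than $h$.

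Suppose that $x$ is the least point of $\mathcal L\cup\partial U$ outside $h\mathbb Z$. The jumps of the tiles at $x$ must cancel. This forces $x\in\mathcal L$, and forces $x$ to be a right endpoint in $U$. But then $U+x$ and $U+h$ overlap just left of $x+h$. This contradiction proves (1).

The cells of $U$, together with $\mathcal D,L\mathcal D,L^2\mathcal D,\dots$, represent each nonnegative integer uniquely. De Bruijn's theorem (Section 7) gives (2), since each $L^j$ is one of its steps $G$. The ordered digit set determines $t_0$, so the count in (3) follows.

An endpoint of a component of $U$ lies in just one cell of each generation. So it has a single preimage in $\mathcal G$, and
$$\text{points projecting within }s\text{ of the endpoint lie within }Cs/h\text{ of its preimage.}\tag{5.1}$$
The projected pieces have $L\,\#U$ components in all, and so they touch at $(L-1)\#U$ **contacts**. Over each contact lie two points of $\mathcal G$. Let $b^-$ and $b^+$ be the second coordinates of the points from the left and right pieces. Transversality gives $v\gtrsim\#U=p/h$. ∎

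Sum, over the components of $U$, the change in $b$ between the preimages of the two endpoints. Each piece accounts for $1/L$ of this total. The remainder is the sum of the jumps at the contacts, so
$$\sum(b^+-b^-)=0.\tag{5.2}$$

**Lemma 14.** *For $t_0\in\mathcal T$ and small $r\le h^C$,*
$$\int_{|s|\le r}\Big|\rho(t_0+s)-\frac{v|s|}{p^2}\Big|ds\lesssim h^{-C}r^{11/5},\qquad\int_{|s|\le r}\Big(M(t_0+s)-\frac Cp\Big)_+ds\lesssim h^{-C}r^{19/10}.$$

*Proof.* Write $r=L^{-R}$. Let $|s|\lesssim r$ and $R-C\le k\le3R/2$. Only points whose $\pi_{t_0}$-projections are within $Cr$ of a contact contribute to $\rho_k(t_0+s)$. By (5.1), their new projections equal $\pi_{t_0}z+sb^\pm+O(r^2/h)$.

So each contact contributes $2p^{-2}(s(b^--b^+))_+$, up to an error $h^{-C}(L^{-k}+L^kr^3)$. By (5.2),
$$\rho_k(t_0+s)=v|s|/p^2+O\big(h^{-C}(L^{-k}+L^kr^3)\big).$$
In particular $\sigma(t_0+[-2r,2r])\lesssim h^{-C}r^2$. Also $E_{3R/2}\lesssim1/p$, since $E_R\lesssim1/p$.

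For $m=R/4$ we have $\|D_m\|_1\lesssim L^{-m}/h+rL^m$. So (3.4) and (3.5) give
$$\int_{|s|\le r}|\rho_{k+1}-\rho_k|\,ds\lesssim h^{-C}r^{9/4}\qquad(k\ge3R/2).$$
Sum this up to $k=CR$, and use Corollary 9 for larger $k$. Both estimates follow. ∎

**Proposition 15.** *Fix $\gamma>0$. Let $G$ be the set of $t$ with $\rho(t)\le\epsilon$ that are farther than $\epsilon^{1-\gamma}$ from every $t_0\in\mathcal T$ with $h(t_0)\ge\epsilon^\gamma$. Then $\int_GM\lesssim\epsilon^{1+c}$ for some $c>0$.*

*Proof of Proposition 5.* Take $\gamma$ small, and apply Lemma 14 with $r=\epsilon^{1-\gamma}$ to each $t_0$ with $h\ge\epsilon^\gamma$. Outside a set on which $M$ has integral $O(\epsilon^{1.05})$, we get
$$M\lesssim1/p,\qquad\big|\rho-v|s|/p^2\big|\le\epsilon^{1.1}.$$
The points where $v|s|/p^2$ is within $\epsilon^{1.1}$ of $\epsilon$ can also be discarded. There are $O(\log^C(1/\epsilon))$ such $t_0$. Proposition 15 handles all remaining slopes. ∎

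The following lemma is proved in Section 6.

**Lemma 16.** *For every $\gamma>0$ there is $\gamma'>0$ with the following property. If $l$ is large, $\#U_l(t)\le L^{2\gamma'l}$ and $p_l(t)\ge L^{-2\gamma'l}$, then some $t_0\in\mathcal T$ satisfies $|t-t_0|\le L^{-(1-\gamma)l}$ and $h(t_0)\ge L^{-\gamma l}$.*

### 5.2. The combinatorial part: proof of Proposition 15

Write $\epsilon=L^{-Y}$.

**Step 1. Initial reductions.** By Corollary 9 and Hölder's inequality, we may discard a set on which $M$ has integral $O(\epsilon^2)$, and assume that on $G$
$$M\le L^{C_0Y},\qquad\sum_{l\ge k/2}|\rho_l-\rho|\le\epsilon .$$
Here $k$ is a large multiple of $Y$. Then $M\lesssim E_k\lesssim L^{C_0Y}$ on $G$.

Let $I$ be an $L$-adic interval of generation $k$ that meets $G$. Then $\sigma(I^+)\lesssim\epsilon|I|$. We have $d_{2m}\le\lambda_m(u_{m+1}\star u_{m+1})$. Also $U_{m+1}(t)\subset U_m(t')$ whenever $|t-t'|\le cL^{-m}$. So (3.2) and Lemma 6 give
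$$\int_I(\rho_m+d_{2m}/p_m^2)\lesssim\epsilon|I|\qquad(m\ge k).$$

Put $n=2^{2C_0+5}k$. Let $G'$ consist of the points of these intervals where $\rho_m+d_{2m}/p_m^2\le Cn\epsilon$ for all $k\le m\le n$. It fills at least half of each $I$, so it suffices to bound $\int_{G'}E_k$.

On $G'$ we have $p_m\ge1/E_m\gtrsim L^{-C_0Y}$ for $m\le n$. So some $m=2^ik\le n/4$ has $p_{2m}\ge\epsilon^{1/2}p_m$. Then $nd_{2m}\ll p_{2m}$, and (2.1) gives $p_{n/2}\approx p_n$. In the rest of this proof we write $u=u_n$, $p=p_n$ and $d=d_n$. We have shown that
$$d\lesssim n\epsilon p^2\quad\text{on }G'.\tag{5.3}$$

**Step 2. The projected measure is almost flat.** Let $l\le10n$. Telescoping gives $\|T^lu-u\|_1\le2ld$.

Counting overlaps gives $\|T^lg\|_2^2\lesssim E_l\|g\|_2^2$ for $g$ with bounded support. Hence $\|T^lu-u\|_2\lesssim n\sqrt{E_ld}$. Since $pf_l\lesssim T^lu*\psi_{l-C}$, we get $p\sqrt{E_l}\lesssim\sqrt p+n\sqrt{E_ld}$. By (5.3) the last term can be absorbed:
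$$E_l\lesssim1/p,\qquad\|T^lu-u\|_2\lesssim n\sqrt{d/p}.\tag{5.4}$$

The measure $p^{-1}T^{10n}u\,dx$ is obtained from $\mu_t$ by moving mass by $O(L^{-10n})$. Consequently, for every union $S$ of intervals of length at least $L^{-8n}$,
$$\big|\mu_t(S)-|S\cap U_n|/p\big|\lesssim nd/p.\tag{5.5}$$

Similarly, for $n\le l\le2n$, we have $\|F_l-p^{-1}u*\omega_l\|_1\lesssim nd/p$. By (2.1), $\int_{U_n}|u*\omega_l-2|\lesssim d$. Now use Chebyshev's inequality, (5.5), and the bound $|F_l'|\le L^{4n}$. This gives
$$\mu_t\{|F_l-2/p|>\theta\}\lesssim n^2\epsilon/\theta\qquad(\epsilon\le\theta\le1).\tag{5.6}$$

**Step 3. How often a point has a near neighbour.** Let $\mathcal A_{i,j}$ be the set of $z\in\mathcal G$ that have a *partner* $z'$ with two properties: the words of $z$ and $z'$ have exactly $i$ initial letters in common, and $|\pi_t(z-z')|\le L^{-i-j}$. By self-similarity, $\alpha(j)=\mu(\mathcal A_{i,j})$ does not depend on $i$. It is nonincreasing in $j$.

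For $C\le j\le n$,
$$\alpha(j)\lesssim\rho_j^*,\qquad d_j\lesssim\alpha(j-C),\qquad\rho_{j+1}\lesssim n^2p^{-3}d_j.\tag{5.7}$$
The first two bounds follow by counting cylinders. For the third, recall that $\rho_{j+1}=\mathbb E\|\mu_t*\chi_j\|_2^2$. Replace $\mu_t$ by $u/p$ using (5.4), and note that
$$\|u*\chi_j\|_2^2\lesssim\|u-u_j\|_2^2+L^{-j}\#U_j\lesssim nd_j .$$

We claim that, for $m\ge0$ and $0\le j+m\le n$,
$$\alpha(j)\lesssim nL^m\big(\alpha(j+m)+n\epsilon\big).\tag{5.8}$$
Take $z\in\mathcal A_{n,j}$ with partner $z'$. Let $Q$ be the cylinder of generation $n+1$ containing $z$. Walk from $\pi_tz$ to $\pi_tz'$ through a grid of mesh $L^{-n-j-m}/2$. Stop at the first cell that either meets $\pi_t(\mathcal G\setminus Q)$ or misses $\pi_t\mathcal G$.

This cell lies in $U_n$. Every point of $\mathcal G$ over it lies in $\bigcup_{i\le n}\mathcal A_{i,j+m}$. By (5.5), the cells so obtained have total length $\gtrsim L^{-m}(p\alpha(j)-Cnd)$. A second application of (5.5) proves (5.8).

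Define $j(a)=\min\{j\in\mathbb Z:\alpha(j)\le L^{-a}\}$. Fix a small $\eta>0$. For $0<a<a'\le(1-\eta)Y$, (5.7) and (5.8) give
$$-C\le j(a)\le n,\qquad j(a')-j(a)\ge a'-a-o(Y).\tag{5.9}$$

Put $j_\circ=j(2\log_Ln)$. All points $z$, except a set of measure at most $1/n$, avoid $\bigcup_{i<n}\mathcal A_{i,j_\circ}$. For these points, $f_{n+j_\circ}(\pi_tz)$ receives contributions only from the cylinder of generation $n$ containing $z$. On the other hand, $f_{n+j_\circ}\gtrsim1/p$ on half of the mass of $\mu_t$, because $|U_{n+j_\circ}|\lesssim p$. Rescaling, we get
$$E_{j_\circ}\gtrsim1/p.\tag{5.10}$$

**Step 4. Convexity.** Let $q$ be even and $a\le(1-\eta)Y$. Suppose that at a point $t_0\in G'$, for some $j_\circ\le j\le j'\le n$,
$$\alpha(j)>L^{-a},\qquad\alpha(j')\le n^{-2}L^{-a},\qquad L^{q(j-j_\circ)}\ge C/p .$$
Let $t_1,\dots,t_q\in G'$ lie within $L^{-j'}/4$ of $t_0$. We claim that the least gap $s$ between $t_0,\dots,t_q$ satisfies
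$$s\lesssim n^3L^{-j-(Y-a)/q}.\tag{5.11}$$

Put $l=n+j$ and $\theta=n^3\epsilon L^a$. By (5.6), we can choose points $z,\tilde z\in\mathcal G$ with the following properties, the sets $\mathcal A$ being taken at $t_0$:

- $z\in\mathcal A_{n,j}$, and $z\notin\mathcal A_{i,j'}$ for all $i<4n$;
- $\tilde z\notin\mathcal A_{i,j_\circ}$ for all $i<4n$, and $F_{l-2}(\pi_{t_0}\tilde z)\lesssim1/p$, by (5.4) and Markov's inequality;
- at each slope $t_\nu$, the values of $F_l$ at the projections of $z$ and $\tilde z$ are within $\theta$ of $2/p_n(t_\nu)$.

Define
$$\Psi_z(t)=L^l\int\exp\big(-L^l|\pi_t(z'-z)|\big)\,d\mu(z'),$$
omitting the cylinder of generation $4n$ that contains $z$. The omission changes the value by less than $\theta$. Define $\Psi_{\tilde z}$ in the same way.

For $|t-t_0|\le L^{-j'}/4$, the choice of $z$ ensures that no $\pi_t(z'-z)$ in the integral changes sign. Therefore
$$\Psi_z^{(q)}(t)=L^l\int\big(L^l(b'-b)\big)^q\exp\big(-L^l|\pi_t(z'-z)|\big)\,d\mu(z').$$
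The integrand is nonnegative. The cylinder of generation $l$ containing a partner of $z$ contributes $\gtrsim L^{qj}$, by transversality.

For $\tilde z$ we have $|b'-\tilde b|\lesssim L^{j_\circ}|\pi_t(z'-\tilde z)|$ throughout the integral. Hence
$$\Psi_{\tilde z}^{(q)}\lesssim L^{qj_\circ}F_{l-2}(\pi_{t_0}\tilde z)\lesssim L^{qj_\circ}/p .$$
So $\Psi_z-\Psi_{\tilde z}$ has $q$-th derivative $\gtrsim L^{qj}$, while its size is at most $4\theta$ at each $t_\nu$. Its divided difference gives $L^{qj}\lesssim\theta s^{-q}$. This proves (5.11).

**Step 5. Counting.** Take a small $\gamma'$ from Lemma 16, applied with $\gamma/2$. Choose constants $\eta\ll\beta\ll\gamma'$. We will use one of two regimes:

- $a_*=2\eta Y$, with $q>C_0/\eta$ even;
- $a_*\ge4\beta Y$, with $q=2$, when $1/p<L^{\beta Y}$.

By (5.9), both regimes ensure the last hypothesis of Step 4 whenever $j\ge j(a_*)-1$.

Put $\Delta=\eta Y/q$, and consider the values $a_\nu=a_*+\nu\Delta\le(1-2\eta)Y$. By pigeonholing, there is $a_\nu'\in[a_\nu,a_\nu+Y^{3/4}]$ such that
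$$j(a_\nu'+Y^{1/4})-j(a_\nu')=O(Y^{1/2}).$$
Put $j_\nu=j(a_\nu')-1$. Split $G'$ into $Y^{O(1)}$ classes by fixing the dyadic size of $p$, the $a'_\nu$, and the boundedly many values of $j(\cdot)$ that we use.

By (5.11), a class meets any interval of length $L^{-j_\nu}$ in a set covered by $L^{o(Y)}$ intervals of length $L^{-j_\nu-(Y-a_\nu)/q}$. So its relative measure in each interval of length $L^{-j(a_*)}$ is at most $L^{-\Sigma+o(Y)}$, where by (5.9)
$$\Sigma=\sum_\nu\min\Big(j_{\nu+1}-j_\nu,\ \frac{Y-a_\nu}{q}\Big)\ge(1-3\eta)Y-a_*-o(Y).\tag{5.12}$$
We need the measure of each class, multiplied by $1/p$, to be at most $L^{-(1+c)Y}$. There are three cases.

*(a) $1/p\ge L^{\beta Y}$.* Use the first regime. By (5.10), the $L^{-j(a_*)}$-neighbourhood of the class lies in $\{E_{j(a_*)}\gtrsim1/p\}$. By Corollary 9 this set has measure $\lesssim(np)^{1+c}$. The gain $p^c$ suffices, since $\eta\ll\beta$.

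*(b) $1/p<L^{\beta Y}$ and $j(8\beta Y)\ge\gamma'Y/2$.* Take $a_*=12\beta Y$. By (5.7), throughout the $L^{-j(a_*)}$-neighbourhood of the class,
$$\rho_{j(8\beta Y)-C}\gtrsim L^{-8\beta Y},\qquad\rho_{j(a_*)+C}\lesssim n^2L^{-9\beta Y}.$$
By Corollary 9, this neighbourhood has measure $\lesssim L^{8\beta Y-c\gamma'Y/2}$. This suffices, since $\beta\ll\gamma'$.

*(c) $1/p<L^{\beta Y}$ and $j(8\beta Y)<\gamma'Y/2$.* Suppose first that $j((1-\gamma')Y)\le Y$. Then (5.7) and (2.1) give $\#U_Y\lesssim L^{\gamma'Y}$. Lemma 16 now contradicts the definition of $G$. So $j((1-\gamma')Y)>Y$.

Take $a_*=4\beta Y$. Over the indices with $a_\nu<(1-\gamma')Y$, the numbers $j_{\nu+1}-j_\nu-\Delta$ sum to at least $\gamma'Y/2$. For these indices, $(Y-a_\nu)/2-\Delta\ge\gamma'Y/3$. Hence the lower bound (5.12) improves by $\gamma'Y/3$, which again suffices. ∎

## 6. Recognizing interval directions

We prove Lemma 16. It is enough to take a sequence $t=t_l$ with
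$$\#U_l\le L^{o(l)},\qquad p_l\ge L^{-o(l)},\tag{6.1}$$
and to find along a subsequence $t_0\in\mathcal T$ with $|t-t_0|\le L^{-l+o(l)}$ and $h(t_0)\ge L^{-o(l)}$. We pass to subsequences freely.

The hypothesis (6.1) survives a change of $t$ by $L^{-l+o(l)}$, if we decrease $l$ by $o(l)$. Indeed, the new set contains the old one, and each of its components meets the old one.

Put $\mathrm e(x)=e^{2\pi ix}$, $\mathbf a=(\pi_tz_i)_i$ and $\varphi(\xi)=\sum_i\mathrm e(a_i\xi)$. If two digits $a_i$ are within $L^{-k}$, where $k\le l$, then $p_k\lesssim(1-1/L)^k$. So the digits are $L^{-o(l)}$-separated.

Fix a smooth probability density $w$ on a small interval $[c,2c]$. Let $u=u_{l-1}$. By (2.1), $\|T^lu-u\|_1\le L^{-l+o(l)}$. Also $|\hat u(\xi)|\le\#U_l/|\xi|$. Evaluating $\widehat{T^lu}$ at $L^{l-1}\xi$ gives
$$X(\xi):=\sum_{0\le i<l}\log|\varphi(L^i\xi)|\le o(l)\qquad\text{on }[c,2c].\tag{6.2}$$

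**Step 1. The sum $\varphi$ is cyclotomic.** By Turán's lemma, the functions $\log|\varphi(L^i\xi)|$ are uniformly integrable on $[c,2c]$. Let $m_i$ be their integrals against $w$.

Call $i$ *generic* if $L^i|\mathbf n\cdot\mathbf a|\notin[1/\log l,\log l]$ for all $\mathbf n\in\mathbb Z^L$ with $|\mathbf n|\le\log l$. All but $o(l)$ indices are generic. Along any sequence of generic indices, after passing to a subsequence, $L^i\xi\mathbf a$ equidistributes in the subtorus $H\subset\mathbb T^L$ annihilated by
$$\{\mathbf n:L^i\,\mathbf n\cdot\mathbf a\to0\}.$$
Then $m_i$ tends to the logarithmic Mahler measure of $\sum_j\mathrm e(x_j)$ restricted to $H$, which is nonnegative.

By (6.2), we can therefore choose generic $i=l-o(l)$ for which this Mahler measure is zero. The vector $\mathbf a$ is within $L^{-l+o(l)}$ of the Lie algebra $\mathfrak h$ of $H$. Since $\mathbf a$ is a fixed affine function of $t$, we may move $t$ by $L^{-l+o(l)}$ and assume that $\mathbf a\in\mathfrak h$.

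Boyd's theorem now gives, for digit vectors in $\mathfrak h$,
$$\varphi(\xi)=\pm\,\mathrm e(\theta_0\xi)\prod_{j\ge1}\big(1-\mathrm e(\theta_j\xi)\big)^{\epsilon_j},\qquad\epsilon_j=\pm1.\tag{6.3}$$
Within each cyclotomic factor, the $\theta_j$ are proportional and the $\epsilon_j$ sum to zero, because $\varphi(0)\ne0$. Each factor gives an edge direction of the Newton polytope. So each $\theta_j$, $j\ge1$, is a fixed nonzero rational multiple of a difference of digits. We may assume that $L^{-o(l)}\le\theta_j\lesssim1$.

Write $\theta_j=L^{-k_j}\vartheta_j$, with $1\lesssim\vartheta_j\le1$ and $|k_j|=o(l)$. Use a single value of $k_j$ for each cyclotomic factor.

**Step 2. A Riesz product.** Put
$$\ell(x)=\log|1-\mathrm e(x)|=-\sum_{n\ne0}\frac{\mathrm e(nx)}{2|n|},\qquad\tilde X(\xi)=\sum_{0\le i<l}\sum_j\epsilon_j\ell(L^i\vartheta_j\xi).$$
For $\lambda\approx1$, let $c_i(\lambda)=\int\tilde X(\xi)\cos(2\pi L^i\lambda\xi)\,w(\xi)\,d\xi$. We claim that
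$$\sum_{i<l}|c_i(\lambda)|=o(l).\tag{6.4}$$

Consider the frequencies $\varsigma=\lambda\sum_{i<l}\varepsilon_iL^i$, with digits $\varepsilon_i\in\{0,\pm1\}$. Let $s(\varsigma)$ be the number of nonzero digits. These frequencies are $\lambda$-separated, since $L\ge3$. Uniformly for $\Theta\gtrsim1$,
$$\sum_{n\ne0}\frac1{|n|}\sum_\varsigma2^{-s(\varsigma)}|\hat w(n\Theta-\varsigma)|\lesssim1.\tag{6.5}$$
To see this, fix the integer part of $n\Theta-\varsigma$ and let $|n|\approx L^m$. The digits above position $m+\log_L\Theta$ have $O(1)$ possibilities. Together with the next $m$ digits, they determine $(n,\varsigma)$ up to $O(1)$ choices. Summing $2^{-s}$ over those $m$ digits gives $O(2^m)$. Now sum $2^mL^{-m}$, and use the rapid decay of $\hat w$.

For $0<\eta<1$, form the nonnegative product
$$\mathcal R(\xi)=\prod_{i<l}\big(1+\eta\,\operatorname{sgn}c_i(\lambda)\cos(2\pi L^i\lambda\xi)\big).$$
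Then $\int\mathcal Rw=O(1)$. The functions $X$ and $\tilde X$ differ by $o(l)$ end terms. Those with negative powers of $L$ are bounded, once grouped by cyclotomic factor. The others have bounded integrals against $\mathcal Rw$, by (6.5). So (6.2) gives $\int\tilde X\mathcal Rw\le o(l)$.

Expand $\mathcal R$. Its constant term contributes $O(1)$, and its linear terms contribute $\eta\sum|c_i|$. By (6.5), the rest contribute $O(\eta^2l)$. Letting $\eta\to0$ slowly proves (6.4).

**Step 3. The factors pair off.** By (6.4) and a diagonal argument, we can choose $i=l-o(l)$, with $l-i\to\infty$, so that for all $j,j_0$ and all rational $r>0$:

- $c_i(r\vartheta_{j_0})\to0$;
- $L^i|\vartheta_j-r\vartheta_{j_0}|$ tends either to $0$ or to $\infty$.

Fix $j_0$. Consider the indices $j$ for which the limit $0$ occurs, and let $q_j$ be the corresponding value of $r$. In the Fourier expansion of $c_i(r\vartheta_{j_0})$, the terms of $\tilde X$ with index $i-m$ contribute $O(L^{-|m|})$. So we may pass to the limit term by term:
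$$\sum_j\epsilon_j\sum_{m\in\mathbb Z}\ \sum_{n\ge1}\frac1n\,\mathbf 1\{nq_j=rL^m\}=0 .$$

Let $P$ be the product of the primes that occur in $L$ and in the $q_j$. Take $r=1/k$, multiply by $\operatorname{M\ddot ob}(k)/k$, where $\operatorname{M\ddot ob}$ is the Möbius function, and sum over $k\mid P$. Only values of $n$ coprime to $P$ survive, which forces $n=1$. Thus
$$\sum_{j:\ q_j\in L^{\mathbb Z}}\epsilon_j=0 .$$
Consequently the factors in (6.3) split into pairs with opposite exponents and
$$\theta_j=L^k\theta_{j'}+O(L^{-l+o(l)}),\qquad0\le k=o(l).\tag{6.6}$$

**Step 4. An exact solution.** Consider the equations $\theta_j=L^k\theta_{j'}$, together with $\mathbf a\in\mathfrak h$. They are affine in $t$. Their coefficients and $2\times2$ minors are sums of boundedly many terms $c_\nu L^{n_\nu}$, with fixed real $c_\nu$ and integers $0\le n_\nu=o(l)$.

The nonzero values of such sums are bounded away from zero. To see this, pass to a subsequence on which each difference of exponents is constant or tends to infinity, and look at the leading nonvanishing group. By (6.6), the minors therefore vanish. So the system has an exact solution $t_0$ with $|t-t_0|\le L^{-l+o(l)}$.

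Translate so that the least digit at $t_0$ is $0$. Then (6.3) becomes $\varphi(\xi)=B(L\xi)/B(\xi)$, where $B$ is a finite product of factors $(1-\mathrm e(\theta\xi))^{\pm1}$ with $\theta>0$. Since $\varphi(0)=L$, the function $B$ has a simple zero at $0$. Telescoping gives
$$\int\mathrm e(\xi x)\,d\mu_{t_0}(x)=\prod_{i\ge0}\frac{\varphi(\xi/L^i)}L=c\,\frac{B(L\xi)}\xi .$$

In the upper half-plane, $B$ is a series of exponentials with a discrete set of frequencies. By uniqueness of the Laplace transform, the distributional derivative of $\mu_{t_0}$ is a locally finite sum of point masses. The sum is finite, because the support is compact. Hence $t_0\in\mathcal T$. Finally, $h(t_0)\ge L^{-o(l)}$, by Lemma 13(2) and the separation of the digits. ∎

## 7. Some standard lemmas

The first result is the Erdős–Kahane argument.

**Lemma 17.** *For some $\tau>0$, the sets*
$$B_l=\{t:|\hat\mu_t(\xi)|>L^{-\tau l}\text{ for some }L^l\le|\xi|\le L^{l+1}\}$$
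*are negligible.*

*Proof.* Every sufficiently thin strip misses some cylinder of a fixed generation. By iteration, a strip of width $s$ has $\mu$-measure $\lesssim s^{c_0}$. Hence $\sigma(I)\lesssim|I|^{c_0}$.

Let $\mathcal Z$ be the lattice dual to two independent differences of centres. For $\zeta\in\mathbb R^2$,
$$|\hat\mu(\zeta)|\le\prod_{i\ge0}\exp\big(-c\operatorname{dist}(L^{-i}\zeta,\mathcal Z)^2\big).$$
Suppose $|\zeta|\lesssim L^l$ and $|\hat\mu(\zeta)|>L^{-\tau l}$. Then $L^{-i}\zeta$ is very close to $\mathcal Z$ for all but $C\tau l$ indices $i\le l$. The lattice point nearest to $L^{-i}\zeta$ determines the next one when both indices are good. Otherwise it leaves boundedly many choices.

For small $\tau$, such $\zeta$ therefore lie in $O(L^{c_0l/2})$ balls of bounded radius. So $B_l$ is covered by that many intervals of length $CL^{-l}$. ∎

We have also used three published results.

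**Turán's lemma** (Nazarov [N]). If $\varphi$ is a linear combination of $L$ exponentials $\mathrm e(a\xi)$ with real $a$, and $E$ is a measurable subset of an interval $I$, then $\sup_I|\varphi|\le(C|I|/|E|)^{L-1}\sup_E|\varphi|$.

**Boyd's theorem** [Boy]. A nonzero Laurent polynomial in several variables with integer coefficients has nonnegative logarithmic Mahler measure. If the measure is zero, the polynomial is $\pm$ a monomial times a product of cyclotomic polynomials evaluated at monomials.

**De Bruijn's theorem** [dB]. Suppose that sets $A_i\subset\mathbb Z_{\ge0}$, each containing $0$ and another element, represent every nonnegative integer uniquely as a finite sum. Then there are integers $g_j\ge2$ and a partition of the indices $j$ into sets $P_i$ such that
$$A_i=\bigoplus_{j\in P_i}G_j\{0,\dots,g_j-1\},\qquad G_j=g_1\cdots g_{j-1}.$$

## 8. Discussion

Theorem 1 shows that $\operatorname{Fav}(\mathcal G_n)\lesssim\log n/n$ for every $\mathcal G$, and that only two rates occur. A projection of positive length does not by itself produce the logarithm. It must be a finite union of intervals, and Lemma 13 describes the digit sets for which this happens.

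The sum defining $\kappa$ can be infinite in length. For the four-corner set in the unit square, the interval directions have slopes $\pm(2\cdot4^k)^{\pm1}$, $k\ge0$. Each has $3\cdot2^k$ contacts, and the formula gives
$$\kappa=\frac{144}\pi\sum_{k\ge0}\frac{8^k}{(1+4^{2k+1})^{3/2}} .$$

We have not determined the second term in case (i). That would require the limiting law of $p_n(t_0+s/n)$, which we expect to come from a birth-and-death process. The proof also uses the common contraction ratio and the absence of rotations throughout.
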